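\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open problem}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\pp}{\mathfrak{p}}
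\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\NC}{\operatorname{NC}}
\newcommand{\Mob}{\operatorname{Mob}}
\newcommand{\gap}{\operatorname{gap}}

\begin{document}
\begin{center}
{\boldmath\LARGE\bf Lebesgue states on type III$_1$ factors\vspace{0.5ex}\\ and optimal rates of mixing}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Marrakchi and Vaes showed that every type III$_1$ factor with separable predual has a faithful normal state with ergodic modular flow, and asked whether this flow can be made mixing, or even be given Lebesgue spectrum. We answer both questions positively. For a norm dense set of states, the modular flow has countable Lebesgue spectrum and is asymptotically free. We also find all possible rates of mixing: for nondecreasing $W$, correlations can be $O(e^{-W(|t|)})$ exactly when $\int_0^\infty W(t) e^{-\pi t}\,dt < \infty$. Finally, every outer action of an infinite amenable group on a separable II$_1$ factor has a cocycle perturbation whose Koopman representation is an infinite multiple of the regular representation.
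\end{abstract}

\section{Introduction}

Let $M$ be a von Neumann algebra and $\St(M)$ its set of faithful normal states. The modular flow of $\vphi \in \St(M)$ induces a unitary representation $U^\vphi$ of $\R$ on $L^2(M,\vphi) \ominus \C 1$, whose coefficients include the \emph{correlation functions}
$$f^\vphi_{x,y}(t) = \vphi(y^* \si^\vphi_t(x)) - \vphi(y^*)\vphi(x) \; , \qquad x,y \in M \; .$$
The state $\vphi$ is \emph{ergodic} if its centralizer $M_\vphi$ is trivial, and \emph{mixing} if all these functions vanish at infinity. We consider two stronger properties. We call $\vphi$ a \emph{Lebesgue state} if $U^\vphi$ is a countably infinite multiple of the regular representation. We call $\vphi$ \emph{freely mixing} if for all $k \geq 2$ and $a_1,\ldots,a_k \in \ker \vphi$,
\begin{equation}\label{eq.free-mixing}
\vphi\bigl(\si^\vphi_{t_1}(a_1) \cdots \si^\vphi_{t_k}(a_k)\bigr) \to 0 \quad\text{as}\quad \gap(\bt) := \min_{1 \leq j < k} |t_{j+1} - t_j| \to \infty \; .
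\end{equation}
This says that translates of given elements by distant times are asymptotically free. It implies mixing of all orders.

The first ergodic state on a nontrivial factor was found by Herman and Takesaki \cite{HT70}, and Longo \cite{Lon78} observed that only type III$_1$ factors can carry one. Marrakchi and Vaes \cite[Theorem A]{MV23} proved that on each III$_1$ factor with separable predual, a generic state is ergodic, and hence weakly mixing. Mixing states were known on special factors, such as Araki-Woods and free Araki-Woods factors built from a mixing representation of $\R$. In \cite[Open problem 4.1]{MV23}, it is asked whether every III$_1$ factor with separable predual has a state for which $U^\vphi$ is mixing, or even a multiple of the regular representation. Since then, Connes' bicentralizer problem has been solved by Houdayer and Marrakchi \cite{HM26}, with other proofs in \cite{OAI26,Zho26}, but to our knowledge this question has stayed open. Our first theorem answers it in its strong form.

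\begin{letterthm}\label{thmA}
For a von Neumann algebra $M \neq \C 1$ with separable predual, the following conditions are equivalent.
\begin{enumerate}
\item $M$ is a factor of type III$_1$.
\item Some $\vphi \in \St(M)$ is mixing.
\item Every normal state on $M$ is a norm limit of freely mixing Lebesgue states.
\end{enumerate}
\end{letterthm}

We derive this from a quantitative result. The KMS condition limits how fast a correlation function can decay. We show that on every III$_1$ factor with separable predual there is no other limit, even if the observables are prescribed in advance.

\begin{letterthm}\label{thmB}
Let $M$ be a type III$_1$ factor with separable predual and let $W : [0,\infty) \to [0,\infty)$ be nondecreasing. The following conditions are equivalent.
\begin{enumerate}
\item $\int_0^\infty W(t) \, e^{-\pi t} \, dt < \infty$.
\item There are $\vphi \in \St(M)$ and $x \in M \setminus \C 1$ with $f^\vphi_{x,x}(t) = O(e^{-W(|t|)})$.
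\item For every countable set $X \subset M$, every normal state on $M$ is a norm limit of freely mixing Lebesgue states $\vphi$ such that $f^\vphi_{x,y}(t) = O(e^{-W(|t|)})$ for all $x,y \in X$.
\end{enumerate}
\end{letterthm}

For instance, the doubly exponential rate $\exp(-e^{\pi |t|}/(1+t^2))$ can be reached on any countably generated $*$-subalgebra of $M$, while $\exp(-e^{\pi |t|}/(1+|t|))$ is impossible for every faithful normal state and every nonscalar element.

Mixing states may form a meager set (Remark \ref{rem.meager}), so the category method of \cite{MV23} cannot give Theorem \ref{thmA}. From that paper we keep the idea of perturbing a state by a density in its centralizer. When this density is almost free from the observables, the correlation functions are approximately multiplied by an explicit function that vanishes at infinity. The approximation only holds on a bounded time interval. We therefore make infinitely many perturbations and fix all their distributions beforehand, so that each one damps the error that the previous one left at large times. The model for such an iteration of approximate free independence is Popa's construction of coarse subfactors and coarse maximal abelian subalgebras in II$_1$ factors \cite{Pop18}.

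The almost free densities come from Houdayer and Isono's version \cite{HI14} of Popa's free independence theorem \cite{Pop95}. As in \cite{HM25}, we apply it to a dense set of states with irreducible centralizer. The existence of these states is our only use of the preprint \cite{HM26}, and it cannot be avoided (Remark \ref{rem.bicentralizer}).

The method also applies to group actions. Let $\cC(\al)$ be the space of unitary $1$-cocycles of an action $\al$ on a II$_1$ factor, with pointwise $\|\cdot\|_2$-convergence. By \cite[Theorem B]{MV23}, outer actions of infinite amenable groups have ergodic cocycle perturbations; see \cite{Iso25} for versions on type III$_1$ factors. In the II$_1$ case, we obtain much more.

\begin{letterthm}\label{thmC}
Let $\al$ be an outer action of a countably infinite amenable group $\Gamma$ on a II$_1$ factor $(M,\tau)$ with separable predual. Fix a countable set $X \subset M$ and any function $w : \Gamma \to (0,\infty)$. For a dense set of $v \in \cC(\al)$, the action $\beta_g = \Ad v_g \circ \al_g$ has both of the following properties.
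\begin{enumerate}
\item Its representation on $L^2(M) \ominus \C 1$ is a countably infinite multiple of the regular representation.
\item $\tau(y^* \beta_g(x)) - \tau(y^*)\tau(x) = O(w(g))$ for all $x,y \in X$.
\end{enumerate}
\end{letterthm}

Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec.states} and Theorem \ref{thmC} in Section \ref{sec.actions}. Section \ref{sec.remarks} contains some comments and questions.

\section{\boldmath Lebesgue states on type III$_1$ factors}\label{sec.states}

We represent $M$ in standard form and write $\xi_\vphi$ for the vector in the positive cone that implements a normal state $\vphi$. We will often use the well known fact that for $x \in M$,
\begin{equation}\label{eq.continuity}
\St(M) \times \R \ni (\vphi,t) \mapsto \si^\vphi_t(x) \quad\text{is $*$-strongly continuous.}
\end{equation}
Indeed, $\vphi \mapsto \xi_\vphi$ is norm continuous and $(1+\Delta_\vphi^{1/2})^{-1}(x\xi_\vphi + Jx^*\xi_\vphi) = x\xi_\vphi$. So the resolvent of $\Delta_\vphi^{1/2}$ is strongly continuous in $\vphi$, and thus $\Delta_\vphi^{it}$ is strongly continuous in $(\vphi,t)$.

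Two deep results enter the proof. The first combines the triviality of the bicentralizer of all III$_1$ factors \cite[Theorem C]{HM26} with \cite[Theorem 3.1]{Haa85}, which then gives one state with irreducible centralizer, and with \cite[Theorem 4]{CS76}, by which the unitary orbit of that state is dense.

\begin{theorem}[{\cite{HM26,Haa85,CS76}}]\label{thm.large}
On a type III$_1$ factor $M$ with separable predual, the states $\theta \in \St(M)$ with $M_\theta' \cap M = \C 1$ are norm dense in $\St(M)$.
\end{theorem}

For such a state, $M_\theta$ is a II$_1$ factor. Fix a free ultrafilter $\om$ on $\N$ and let $M^\om$ be the Ocneanu ultrapower. The second result is a special case of \cite[Theorem A]{HI14}.

\begin{theorem}[{\cite{HI14}}]\label{thm.free}
With $M$ and $\theta$ as in Theorem \ref{thm.large}, there is a unitary $v \in (M_\theta)^\om$ such that $M$ and $vMv^*$ are free in $(M^\om,\theta^\om)$.
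\end{theorem}

We first construct the distributions of our perturbations. Our Fourier transform is $\widehat\nu(t) = \int e^{ist}\,d\nu(s)$. Let $\cP$ be the set of probability measures $\nu$ on $\R$ for which $d\nu^+(s) = e^s \, d\nu(s)$ is also a probability measure. Put
$$d(\nu) = \int |e^s - 1| \, d\nu(s) \qquad\text{and}\qquad q_\nu(t) = \widehat{\nu}(t) \, \widehat{\nu^+}(-t) \; .$$

\begin{lemma}\label{lem.measures}
Let $W : [0,\infty) \to [0,\infty)$ be nondecreasing with $\int_0^\infty W(t) e^{-\pi t}\,dt < \infty$, and let $\delta > 0$. There is a $\nu \in \cP$ with a bounded, a.e.\ positive density such that $d(\nu) < \delta$ and $\widehat\nu(t) = o(e^{-W(|t|)})$ as $|t| \to \infty$.
\end{lemma}
\begin{proof}
By monotonicity, $\sum_{j \geq 0} (1+W(2j+2)) e^{-2\pi j} < \infty$. So there are $r_j > 0$ with
$$\sum_{j \geq 0} r_j e^{-2\pi j} < \infty \qquad\text{and}\qquad \frac{r_j}{1+W(2j+2)} \to \infty \; .$$
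On the half-plane $\Re u \geq 0$, the function $\chi(u) = u/(1+u)$ satisfies $|\chi(u)| \leq |u|$ and $\Re \chi(u) \geq 0$, with $\Re\chi(u) \geq 1/2$ when $|u| \geq 1$. For $z$ in the strip $S = \{-1/2 \leq \Im z \leq 0\}$, both $ie^{2\pi z}$ and its inverse lie in this half-plane. Hence
$$G(z) = \sum_{j \geq 0} r_j \Bigl( \chi\bigl(i e^{2\pi(z-j)}\bigr) + \chi\bigl(-i e^{-2\pi(z+j)}\bigr) \Bigr)$$
is continuous on $S$ and holomorphic in its interior. We have $\Re G \geq 0$ on $S$, and $\Re G(t) \geq r_j/2$ for real $t$ with $|t| \geq j$.

Take a Gaussian function $g$ with $\|g\|_2 = 1$ and $\int |e^s-1| \, g(s)^2 \, ds < \delta/2$. For $\eps > 0$, put
$$H_\eps = \widehat g \, e^{-\eps G} \qquad\text{and}\qquad g_\eps(s) = \frac{1}{2\pi} \int_\R H_\eps(t) e^{-ist}\,dt \; .$$
Since $|H_\eps| \leq |\widehat g|$ on $S$, the function $g_\eps$ is bounded and extends to a nonzero entire function. In particular it is nonzero a.e. Moving the contour to $\Im z = -1/2$ shows that $e^{s/2} g_\eps(s)$ is the inverse Fourier transform of $t \mapsto H_\eps(t-i/2)$. By Plancherel and dominated convergence, $g_\eps \to g$ in $L^2(\R,(1+e^s)\,ds)$ as $\eps \to 0$. Fix $\eps$ such that the probability measure $\mu = \|g_\eps\|_2^{-2} |g_\eps|^2 \, ds$ has $\int |e^s-1|\,d\mu < \delta/2$.

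If $2j \leq |t| < 2j+2$ and $u \in \R$, one of $|u|$ and $|u+t|$ is at least $j$. Therefore
$$\|g_\eps\|_2^2 \, |\widehat\mu(t)| = \frac{1}{2\pi} \Bigl| \int_\R H_\eps(u+t) \overline{H_\eps(u)} \, du \Bigr| \leq e^{-\eps r_j/2} \; .$$
As $W(|t|) \leq W(2j+2)$, it follows that $\widehat\mu(t) = o(e^{-W(|t|)})$. Put $Z = \int e^s \, d\mu$ and let $\nu$ be the translate of $\mu$ by $-\log Z$. Then $\nu \in \cP$, $|\widehat\nu| = |\widehat\mu|$ and $d(\nu) \leq |Z-1| + \int |e^s-1|\,d\mu < \delta$.
\end{proof}

To follow correlations of higher order, we use free cumulants, for which we refer to \cite[Lectures 9--11]{NS06}. Let $\NC(k)$ be the lattice of noncrossing partitions of $\{1,\ldots,k\}$, with M\"obius function $\Mob$ and Kreweras complement $K$. For $\vphi \in \St(M)$, $\ba \in M^k$ and $\bt \in \R^k$, put
\begin{gather*}
m^\vphi(\ba,\bt) = \vphi\bigl(\si^\vphi_{t_1}(a_1) \cdots \si^\vphi_{t_k}(a_k)\bigr) \; ,\\
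\kappa^\vphi_\rr(\ba,\bt) = \sum_{\qq \leq \rr} \Mob(\qq,\rr) \prod_{B \in \qq} m^\vphi(\ba|_B,\bt|_B) \qquad\text{for $\rr \in \NC(k)$.}
\end{gather*}
Then $m^\vphi = \sum_\pp \kappa^\vphi_\pp$. Each $\kappa^\vphi_\pp$ is a product of cumulants indexed by the blocks of $\pp$, a singleton $\{j\}$ contributing the factor $\vphi(a_j)$. We view $\kappa^\vphi(\ba,\bt)$ as a vector in $\ell^\infty(\NC(k))$. Its norm is at most $\prod_j \|a_j\|$ times a constant that depends only on $k$.

A perturbation with distribution $\nu \in \cP$ will act on these vectors through a matrix $A^\nu(\bt)$, which we now define. Set $t_{k+1} = t_1$. For $V \subset \{1,\ldots,k\}$, let $s_V(\bt) = \sum_{j \in V} (t_{j+1}-t_j)$, and let $\nu_V = \nu^+$ if $k \in V$ and $\nu_V = \nu$ otherwise. Put
\begin{equation}\label{eq.matrix}
c^\nu_\pp(\bt) = \prod_{V \in K(\pp)} \widehat{\nu_V}(s_V(\bt)) \; , \qquad A^\nu(\bt)_{\rr,\pp} = \sum_{\pp \leq \qq \leq \rr} \Mob(\qq,\rr) \prod_{B \in \qq} c^\nu_{\pp|_B}(\bt|_B) \; ,
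\end{equation}
where an empty sum is zero. For $k = 2$, this matrix is diagonal, with entry $1$ at the partition into singletons and entry $q_\nu(t_2-t_1)$ at the partition with one block. In general, column $\pp$ is governed by
$$D_\pp(\bt) = \max \bigl\{ |t_i - t_j| \bigm| \text{$i$ and $j$ lie in the same block of $\pp$} \bigr\} \; .$$

\begin{lemma}\label{lem.matrices}
Let $\pp,\rr \in \NC(k)$ and $\nu \in \cP$.
\begin{enumerate}
\item We have $|A^\nu(\bt)_{\pp,\pp}| \leq 1$ and $|A^\nu(\bt)_{\rr,\pp}| \leq C_k$, where $C_k$ depends only on $k$.
\item Let $T > 0$. As $d(\nu) \to 0$, we have $A^\nu(\bt)_{\rr,\pp} \to \delta_{\rr,\pp}$ uniformly on $\{\bt \mid D_\pp(\bt) \leq T\}$.
\item If $\nu$ is absolutely continuous, then $A^\nu(\bt)_{\rr,\pp} \to 0$ as $D_\pp(\bt) \to \infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement 1 holds because $|c^\nu_\pp| \leq 1$. For the others, we first show that
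\begin{equation}\label{eq.comparison}
k^{-1} D_\pp(\bt) \leq \max_{V \in K(\pp)} |s_V(\bt)| \leq k \, D_\pp(\bt) \; .
\end{equation}
If $i < j$ are in the same block of $\pp$, then $\{i,\ldots,j-1\}$ is a union of blocks $V$ of $K(\pp)$, and $t_j - t_i$ is the sum of the corresponding $s_V(\bt)$. This gives the first inequality. Next, view a partition as the permutation that runs through each block in increasing cyclic order. Then $\pp \circ K(\pp)$ is the cycle $j \mapsto j+1$, see \cite[Lecture 18]{NS06}. For $V \in K(\pp)$, we get $V + 1 = \pp(V)$ modulo $k$. So $s_V(\bt) = \sum_{j \in V}(t_{\pp(j)} - t_j)$, which gives the second inequality.

When $d(\nu) \to 0$, both $\nu$ and $\nu^+$ tend weakly to $\delta_0$. By \eqref{eq.comparison}, $c^\nu_\pp \to 1$ uniformly on $\{D_\pp \leq T\}$. When $\nu$ is absolutely continuous, \eqref{eq.comparison} and the Riemann-Lebesgue lemma give $c^\nu_\pp(\bt) \to 0$ as $D_\pp(\bt) \to \infty$. Statements 2 and 3 follow, because $D_\pp(\bt) = \max_{B \in \qq} D_{\pp|_B}(\bt|_B)$ whenever $\pp \leq \qq$, and $\sum_{\pp \leq \qq \leq \rr} \Mob(\qq,\rr) = \delta_{\rr,\pp}$.
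\end{proof}

We can now carry out a single perturbation.

\begin{lemma}\label{lem.perturbation}
Let $M$ be a type III$_1$ factor with separable predual, $\vphi \in \St(M)$ and $\nu \in \cP$. Let $\cF \subset M$ be finite, $n \in \N$ and $L,\eps > 0$. There is a $\psi \in \St(M)$ with $\|\psi - \vphi\| < d(\nu) + \eps$ such that
\begin{equation}\label{eq.one-step}
\bigl| \kappa^\psi_\rr(\ba,\bt) - \bigl(A^\nu(\bt) \kappa^\vphi(\ba,\bt)\bigr)_\rr \bigr| < \eps
\end{equation}
whenever $k \leq n$, $\ba \in \cF^k$, $\rr \in \NC(k)$ and $D_\rr(\bt) \leq L$, and such that
\begin{equation}\label{eq.one-step-two}
| f^\psi_{x,y}(t) - q_\nu(t) f^\vphi_{x,y}(t) | < \eps \quad\text{for all $x,y \in \cF$ and $|t| \leq L$.}
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $\cF = \cF^*$ and $n \geq 2$. Then \eqref{eq.one-step-two} is the case $\ba = (y^*,x)$, $\bt = (0,t)$ of \eqref{eq.one-step}. Define
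$$m^{\vphi,\nu}(\ba,\bt) = \sum_{\pp \in \NC(k)} c^\nu_\pp(\bt) \, \kappa^\vphi_\pp(\ba,\bt) \; .$$
Since cumulants factor over blocks, \eqref{eq.matrix} says that
$$\bigl(A^\nu(\bt) \kappa^\vphi(\ba,\bt)\bigr)_\rr = \sum_{\qq \leq \rr} \Mob(\qq,\rr) \prod_{B \in \qq} m^{\vphi,\nu}(\ba|_B,\bt|_B) \; .$$
If $D_\rr(\bt) \leq L$, every tuple $\bt|_B$ in this sum has diameter at most $L$. The functions $m^\psi$ and $m^{\vphi,\nu}$ are uniformly bounded and do not change when all times are translated by the same amount. So it is enough to find $\psi$ with $\|\psi-\vphi\| < d(\nu)+\eps$ for which $m^\psi(\ba,\cdot)$ is as close as we wish to $m^{\vphi,\nu}(\ba,\cdot)$, uniformly on $[-L,L]^k$, for all $k \leq n$ and $\ba \in \cF^k$.

By \eqref{eq.continuity} and Theorem \ref{thm.large}, we may assume that $M_\vphi' \cap M = \C 1$. We may also assume that $\nu$ has compact support. Indeed, restricting $\nu$ to $[-R,R]$, normalizing and translating gives measures $\nu_R \in \cP$ with $d(\nu_R) \to d(\nu)$ and with $\nu_R \to \nu$, $\nu_R^+ \to \nu^+$ weakly, so that $c_\pp^{\nu_R} \to c^\nu_\pp$ locally uniformly.

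The II$_1$ factor $M_\vphi$ contains a self-adjoint element with distribution $\nu$. Conjugate it by unitaries of $M_\vphi$ that represent the unitary $v$ of Theorem \ref{thm.free}. We obtain self-adjoint $h_l \in M_\vphi$, all with distribution $\nu$, such that $h = (h_l)^\om$ is free from $M$ with respect to $\vphi^\om$. The states $\psi_l = \vphi(e^{h_l} \, \cdot \,) \in \St(M)$ satisfy
$$\|\psi_l - \vphi\| \leq d(\nu) \qquad\text{and}\qquad \si^{\psi_l}_t = \Ad e^{ith_l} \circ \si^\vphi_t \; .$$
Let $\bt^l$ be any sequence in $[-L,L]^k$ and put $\bt = \lim_{l \to \om} \bt^l$. As $\|h_l\|$ is bounded, the sequence $\si^{\psi_l}_{t^l_j}(a_j)$ represents $e^{it_j h} \si^\vphi_{t_j}(a_j) e^{-it_j h} \in M^\om$. Since $h$ centralizes $\vphi^\om$, we find that
$$\lim_{l \to \om} m^{\psi_l}(\ba,\bt^l) = \vphi^\om\bigl( \si^\vphi_{t_1}(a_1) \, b_1 \, \si^\vphi_{t_2}(a_2) \, b_2 \cdots \si^\vphi_{t_k}(a_k) \, b_k \bigr) \; ,$$
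where $b_j = e^{i(t_{j+1}-t_j)h}$ for $j < k$ and $b_k = e^{i(t_1-t_k)h} e^h$. By the formula for alternating moments of two free families \cite[Theorem 14.4]{NS06}, the right hand side equals
$$\sum_{\pp \in \NC(k)} \kappa^\vphi_\pp(\ba,\bt) \prod_{V \in K(\pp)} \vphi^\om\Bigl( \prod_{j \in V} b_j \Bigr) = m^{\vphi,\nu}(\ba,\bt) = \lim_{l \to \om} m^{\vphi,\nu}(\ba,\bt^l) \; .$$
The sequence $\bt^l$ was arbitrary, so $m^{\psi_l}(\ba,\cdot) \to m^{\vphi,\nu}(\ba,\cdot)$ uniformly on $[-L,L]^k$ as $l \to \om$. We take $\psi = \psi_l$ for a suitable $l$.
\end{proof}

A norm limit of faithful states need not be faithful. In our construction, faithfulness will come from the convergence of the correlation functions.

\begin{lemma}\label{lem.faithful}
Let $M$ be a factor and let $\vphi_n \in \St(M)$ converge in norm to a state $\vphi$. If $f^{\vphi_n}_{x,x}$ converges locally uniformly on $\R$ for every $x$ in a $\si$-weakly dense subspace $\cX \subset M$, then $\vphi$ is faithful.
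\end{lemma}
\begin{proof}
Let $P_{n,R}$ be the spectral projection of $\log\Delta_{\vphi_n}$ for $(-\infty,-R)$. For $x \in \cX$, the spectral measure of $\log \Delta_{\vphi_n}$ in the vector $x\xi_{\vphi_n}$ has Fourier transform $f^{\vphi_n}_{x,x} + |\vphi_n(x)|^2$. By L\'evy's continuity theorem, these measures form a tight sequence. Since $\xi_{\vphi_n} \to \xi_\vphi$, we get
\begin{equation}\label{eq.tight}
\lim_{R \to \infty} \limsup_n \|P_{n,R} \, x \xi_\vphi\| = 0 \; .
\end{equation}
Because $\cX\xi_\vphi$ is norm dense in $M\xi_\vphi$, this holds for all $x \in M$.

Let $p$ be the support of $\vphi$ and take $x \in (1-p)Mp$. For every $R$,
$$\|(1-P_{n,R}) x \xi_{\vphi_n}\|^2 \leq e^R \, \|\Delta_{\vphi_n}^{1/2} x\xi_{\vphi_n}\|^2 = e^R \vphi_n(xx^*) \to e^R \vphi(xx^*) = 0 \; .$$
Together with \eqref{eq.tight}, this gives $\vphi(x^*x) = 0$. As $x^*x \in pMp$, we get $x = 0$. So $(1-p)Mp = \{0\}$, and $p = 1$ because $M$ is a factor.
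\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Clearly 3 implies 2. Assume 2 and put $f = f^\vphi_{x,x}$. Then $f(0) > 0$, and by the KMS condition $f$ extends to a bounded continuous function on $\{-1 \leq \Im z \leq 0\}$ that is holomorphic in the interior. The map $z \mapsto e^{\pi z}$ sends the open strip onto the lower half-plane. The boundary values of a nonzero bounded holomorphic function $F$ on that half-plane satisfy $\int_\R \bigl|\log|F(u)|\bigr| (1+u^2)^{-1} \, du < \infty$, see \cite[Section II.4]{Gar81}. Thus
$$\int_0^\infty \frac{\log |f(t)|}{\cosh \pi t} \, dt > -\infty \; ,$$
and 1 follows.

It remains to prove $1 \Rightarrow 3$. Replacing $W(t)$ by $W(t)+t$, we may assume that $W(t) \geq t$. Choose linearly independent contractions $x_0 = 1, x_1, x_2, \ldots$ whose linear span $\cX$ contains $X$ and is $\si$-weakly dense in $M$. Write $X_n = \{x_0,\ldots,x_n\}$. Since $\St(M)$ is dense among the normal states, it suffices to fix $\vphi_1 \in \St(M)$ and $\delta > 0$ and to construct a state as in 3 within distance $\delta$ of $\vphi_1$.

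\medskip\noindent{\bf Step 1: the measures.} Put $T_1 = 1$. Given $T_n$, Lemmas \ref{lem.measures} and \ref{lem.matrices}(2) provide $\nu_n \in \cP$, with a bounded a.e.\ positive density, such that $q_n = q_{\nu_n}$ and $A_n = A^{\nu_n}$ satisfy
\begin{gather}
d(\nu_n) < 2^{-n-1}\delta \; , \qquad q_n(t) = o(e^{-W(|t|)}) \; , \notag\\
|A_n(\bt)_{\rr,\pp} - \delta_{\rr,\pp}| \leq 2^{-n} \quad\text{if $k \leq n$, $\pp,\rr \in \NC(k)$ and $D_\pp(\bt) \leq T_n$.}\label{eq.small}
\end{gather}
By Lemma \ref{lem.matrices}(3), we then choose $T_{n+1} > T_n + 1$ such that
\begin{equation}\label{eq.large}
|A_n(\bt)_{\rr,\pp}| \leq 2^{-n} \quad\text{if $k \leq n$, $\pp,\rr \in \NC(k)$ and $D_\pp(\bt) \geq T_{n+1}$.}
\end{equation}
By \eqref{eq.small} for $k=2$, the products $Q_n = \prod_{m \geq n} q_m$ converge locally uniformly, and $Q_n \to 1$ locally uniformly. Each $Q_n$ is continuous and positive definite, with $Q_n(0) = 1$ and $Q_n(t) = o(e^{-W(|t|)})$.

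Fix $k$. For $\bt \in \R^k$, let $b_n(\bt)$ be the sum of the absolute values of the off-diagonal entries of $A_n(\bt)$. Given $\pp$ and $\bt$, at most one $n$ satisfies $T_n < D_\pp(\bt) < T_{n+1}$. So by \eqref{eq.small}, \eqref{eq.large} and Lemma \ref{lem.matrices}(1), the operator norms on $\ell^\infty(\NC(k))$ satisfy
\begin{equation}\label{eq.bounded}
\|A_n(\bt)\| \leq 1 + b_n(\bt) \quad\text{with}\quad \sum_{n \geq k} b_n(\bt) \leq B_k := |\NC(k)|^2 (C_k+1) \quad\text{for all $\bt \in \R^k$.}
\end{equation}

\medskip\noindent{\bf Step 2: the states.} Put $\eps_0 = 1$ and suppose that $\vphi_n \in \St(M)$ and $\eps_{n-1}$ have been chosen. Define a continuous function $G_n : \R \to M_n(\C)$ by
$$G_n(s)_{ij} = \frac{1}{2\pi} \int_\R Q_n(t) \, f^{\vphi_n}_{x_j,x_i}(t) \, e^{-ist} \, dt \; , \qquad 1 \leq i,j \leq n \; .$$
We claim that each $G_n(s)$ is positive and invertible. The function $q_n$ is the Fourier transform of the convolution $p_n$ of two a.e.\ positive probability densities, one of which is bounded. So $p_n$ is bounded, continuous and everywhere positive. If $c \in \C^n$ is nonzero, then $x = \sum_{j=1}^n c_j x_j$ is not a scalar, so $Q_{n+1} f^{\vphi_n}_{x,x}$ is the Fourier transform of a nonzero finite positive measure $\mu$. Hence $\langle G_n(s)c,c \rangle = (p_n * \mu)(s) > 0$, as claimed. We can therefore choose $0 < \eps_n \leq \eps_{n-1}/2$ with
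\begin{equation}\label{eq.gram}
G_n(s) \geq 2n\eps_n 1 \quad\text{for all $s \in [-n,n]$.}
\end{equation}

Next we choose $\vphi_{n+1} \in \St(M)$ with $\|\vphi_{n+1} - \vphi_n\| < 2^{-n}\delta$ such that
\begin{align}
\bigl| Q_{n+1}(t) \bigl( f^{\vphi_{n+1}}_{x,y}(t) - q_n(t) f^{\vphi_n}_{x,y}(t) \bigr) \bigr| &\leq \eps_n e^{-W(|t|)} \; ,\label{eq.two}\\
\bigl\| A_{n+1}(\bt) \bigl( \kappa^{\vphi_{n+1}}(\ba,\bt) - A_n(\bt) \kappa^{\vphi_n}(\ba,\bt) \bigr) \bigr\|_\infty &\leq \eps_n \label{eq.all}
\end{align}
for all $x,y \in X_n$, $k \leq n$, $\ba \in X_n^k$ and for \emph{all} $t \in \R$ and $\bt \in \R^k$. To see that this is possible, note that the two differences in brackets are bounded by a constant depending only on $n$, whatever $\vphi_{n+1}$ is. Since $Q_{n+1}(t) = o(e^{-W(|t|)})$, there is an $L$, independent of $\vphi_{n+1}$, such that \eqref{eq.two} is automatic for $|t| > L$. By Lemma \ref{lem.matrices}(3), after increasing $L$, the columns $\pp$ of $A_{n+1}(\bt)$ with $D_\pp(\bt) > L$ contribute at most $\eps_n/2$ to \eqref{eq.all}. What remains involves the first difference only for $|t| \leq L$, and the entry $\pp$ of the second difference only for $D_\pp(\bt) \leq L$. Lemma \ref{lem.perturbation}, applied to $\vphi_n$ and $\nu_n$, makes these as small as we wish.

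\medskip\noindent{\bf Step 3: the limit and its rate of mixing.} The $\vphi_n$ converge in norm to a normal state $\vphi$ with $\|\vphi - \vphi_1\| < \delta$. Since $Q_{n+1} q_n = Q_n$, \eqref{eq.two} shows that $Q_n f^{\vphi_n}_{x,y}$ converges uniformly for all $x,y \in \cX$. Thus $f^{\vphi_n}_{x,y}$ converges locally uniformly, and $\vphi$ is faithful by Lemma \ref{lem.faithful}. By \eqref{eq.continuity}, the limit is $f^\vphi_{x,y}$. Summing \eqref{eq.two}, we get
\begin{equation}\label{eq.limit}
\bigl| f^\vphi_{x,y}(t) - Q_n(t) f^{\vphi_n}_{x,y}(t) \bigr| \leq 2\eps_n e^{-W(|t|)} \quad\text{for all $x,y \in X_n$ and $t \in \R$.}
\end{equation}
In particular, $f^\vphi_{x,y}(t) = O(e^{-W(|t|)})$ for all $x,y \in \cX$.

\medskip\noindent{\bf Step 4: $\vphi$ is a Lebesgue state.} The vectors $\zeta_j = (x_j - \vphi(x_j)1)\xi_\vphi$, $j \geq 1$, are total in $L^2(M,\vphi) \ominus \C 1$, and the functions $\langle U^\vphi_t \zeta_j,\zeta_i \rangle = f^\vphi_{x_j,x_i}(t)$ are integrable. So the spectrum of $U^\vphi$ is absolutely continuous. We can thus write $L^2(M,\vphi) \ominus \C 1 = \int^\oplus_\R H_s \, ds$, with $U^\vphi_t$ acting on $H_s$ as $e^{ist}$. For a.e.\ $s$,
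$$\langle \zeta_j(s),\zeta_i(s) \rangle = \frac{1}{2\pi} \int_\R f^\vphi_{x_j,x_i}(t) \, e^{-ist} \, dt \; .$$
By \eqref{eq.limit} and because $W(t) \geq t$, this number is within $\eps_n$ of $G_n(s)_{ij}$ when $1 \leq i,j \leq n$. By \eqref{eq.gram}, the Gram matrix of $\zeta_1(s),\ldots,\zeta_n(s)$ is invertible for a.e.\ $s \in [-n,n]$. This holds for all $n$, so $H_s$ is infinite dimensional for a.e.\ $s \in \R$. Hence $\vphi$ is a Lebesgue state.

\medskip\noindent{\bf Step 5: $\vphi$ is freely mixing.} Fix $k \geq 2$. First suppose that each $a_j$ has the form $x_i - \vphi(x_i)1$. Let $n \geq k$ be so large that these $x_i$ lie in $X_n$. Put
$$E_m(\bt) = \|A_m(\bt) \kappa^{\vphi_m}(\ba,\bt)\|_\infty \; .$$
By \eqref{eq.all}, multilinearity and \eqref{eq.bounded}, we have
$$E_{m+1}(\bt) \leq (1+b_{m+1}(\bt)) \, E_m(\bt) + 2^k \eps_m \quad\text{for all $m \geq n$.}$$
For fixed $\bt$, \eqref{eq.small} and \eqref{eq.continuity} give $E_m(\bt) \to \|\kappa^\vphi(\ba,\bt)\|_\infty$. Using \eqref{eq.bounded} again, we conclude that
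\begin{equation}\label{eq.cumulant-bound}
\|\kappa^\vphi(\ba,\bt)\|_\infty \leq e^{B_k} \bigl( E_n(\bt) + 2^{k+1}\eps_n \bigr) \quad\text{for all $\bt \in \R^k$.}
\end{equation}
We estimate $E_n(\bt)$ one column at a time. If $\pp \in \NC(k)$ has a singleton $\{j\}$, then $\kappa^{\vphi_n}_\pp(\ba,\bt)$ contains the factor $\vphi_n(a_j)$, whose modulus is at most $\|\vphi_n - \vphi\|$. Suppose that $\pp$ has no singleton. Every noncrossing partition has a block that is an interval, so some block of $\pp$ contains two consecutive integers and $D_\pp(\bt) \geq \gap(\bt)$. By Lemma \ref{lem.matrices}(3), column $\pp$ of $A_n(\bt)$ tends to zero as $\gap(\bt) \to \infty$. Therefore
$$\limsup_{\gap(\bt) \to \infty} E_n(\bt) \leq C'_k \, \|\vphi_n - \vphi\| \; ,$$
where $C'_k$ depends only on $k$. Insert this in \eqref{eq.cumulant-bound} and let $n \to \infty$. Since $m^\vphi = \sum_\pp \kappa^\vphi_\pp$, we obtain \eqref{eq.free-mixing} for these tuples $\ba$.

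For the general case, take any sequence $\bt^l \in \R^k$ with $\gap(\bt^l) \to \infty$. As the $\si^\vphi_t$ preserve $\vphi$, the formula $\iota_j(a) = (\si^\vphi_{t^l_j}(a))^\om$ defines a state preserving, hence normal, $*$-homomorphism $M \to M^\om$. The multilinear form
$$(a_1,\ldots,a_k) \mapsto \vphi^\om(\iota_1(a_1) \cdots \iota_k(a_k)) = \lim_{l \to \om} m^\vphi(\ba,\bt^l)$$
is $\si$-weakly continuous in each variable. It vanishes on tuples of elements $x_i - \vphi(x_i)1$, whose span is $\si$-weakly dense in $\ker\vphi$. So it vanishes on $(\ker\vphi)^k$. Since the sequence $\bt^l$ was arbitrary, $\vphi$ is freely mixing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Theorem \ref{thmB} with $W = 0$ gives $1 \Rightarrow 3$, and $3 \Rightarrow 2$ is immediate. A mixing state is ergodic, so $2 \Rightarrow 1$ is Longo's result \cite{Lon78}; see also \cite[Lemma 2.1]{MV23}.
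\end{proof}

\section{\boldmath Mixing actions on type II$_1$ factors}\label{sec.actions}

In this section, $\Gamma$, $M$ and $\al$ are as in Theorem \ref{thmC}. We write $\lambda$ for the regular representation of $\Gamma$, and keep the symbols $\al$ and $\tau$ for the induced action and the trace on $M^\om$. By \cite[Lemma 4.2]{PSV18}, there is a unitary $V \in M^\om$ such that $M$ and the algebras $\al_g(VMV^*)$, $g \in \Gamma$, form a free family. Following \cite[Section 3]{MV23}, we use this to find almost invariant unitaries whose translates generate an algebra that is free from $M$. We need more precise information on their correlations, which the next lemma provides.

\begin{lemma}\label{lem.unitary}
Let $F \subset \Gamma$ be finite and $\delta > 0$. There are a unitary $U \in M^\om$, a finitely supported function $q : \Gamma \to [0,1]$ with $q(e) = 1$ and a number $c > 0$ such that the following hold.
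\begin{enumerate}
\item $\|\al_g(U) - U\|_2 < \delta$ and $q(g) > 1-\delta$ for all $g \in F$.
\item $\tau\bigl((UbU^*)^* \al_g(UaU^*)\bigr) = q(g) \, \tau(b^*\al_g(a))$ for all $g \in \Gamma$ and all $a,b \in M$ of trace zero.
\item $q - c\,\delta_e$ is positive definite.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a standard semicircular element $s \in VMV^*$. For a finitely supported real unit vector $\xi \in \ell^2(\Gamma)$, put $s(\xi) = \sum_g \xi(g) \al_g(s)$ and $\rho(g) = \langle \lambda_g\xi,\xi \rangle$. Then $s(\xi)$ is standard semicircular and $\al_g(s(\xi)) = s(\lambda_g\xi)$. Let $U = \operatorname{sign}(s(\xi))$.

Expand $\operatorname{sign} = \sum_{m \geq 1} \gamma_m P_m$ in the orthonormal polynomials of the semicircle law. We have $\sum_m \gamma_m^2 = 1$, and infinitely many $\gamma_m$ are nonzero. On the full Fock space, $P_m(s(\xi))$ maps the vacuum to $\xi^{\otimes m}$. Hence
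$$p(g) := \tau(U^*\al_g(U)) = \sum_{m \geq 1} \gamma_m^2 \, \rho(g)^m \; .$$
Put $q = p^2$, which has finite support. The unitary $Y = U^*\al_g(U)$ is free from $M$. So the left hand side of 2 is $\tau(b^* Y \al_g(a) Y^*) = |\tau(Y)|^2 \tau(b^*\al_g(a))$, which proves 2.

By amenability, we can take $\rho$, and hence $p$, as close to $1$ on $F$ as we wish. This gives 1. After a small change of $\xi$, we may also assume that $|\xi|$ attains its maximum at only one point. Then $|\rho(g)| < 1$ for $g \neq e$. As $\rho$ has finite support, there is an $m$ with $\gamma_m \neq 0$ and $\|\rho^m - \delta_e\|_1 \leq 1/2$, so that $\rho^m - \delta_e/2$ is positive definite. With $c = \gamma_m^2/2$, the function $p - c\,\delta_e$ is positive definite, and so is $q - c\,\delta_e = (p - c\,\delta_e)p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Cocycle perturbations of $\al$ are again outer. So it suffices to fix a finite set $F_1 \subset \Gamma$ and $\delta > 0$, and to find a suitable $v$ with $\|v_g - 1\|_2 < \delta$ for $g \in F_1$. Decreasing $w$, we may assume that $\sum_g w(g) \leq 1$. Choose $x_1,x_2,\ldots \in M$ that form an orthonormal basis of $L^2(M) \ominus \C 1$ and such that $X \subset \operatorname{span}\{1,x_1,x_2,\ldots\}$.

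Let $F_1 \subset F_2 \subset \cdots$ be finite sets with union $\Gamma$. Apply Lemma \ref{lem.unitary} to $F_n$ and $2^{-n}\delta$ to get $U_n$, $q_n$ and $c_n$. The functions $Q_n = \prod_{m \geq n} q_m$ have finite support and tend to $1$ pointwise. Moreover, $Q_n - c_n\delta_e = (q_n - c_n\delta_e)Q_{n+1}$ is positive definite. Fix $\eps_n > 0$ with $\eps_{n+1} \leq \eps_n/2$ and $2n\eps_n < c_n$.

We define unitaries $z_n \in M$ by induction, starting from $z_1 = 1$, and write
$$v^n_g = z_n^*\al_g(z_n) \; , \qquad f^n_{ij}(g) = \tau\bigl( (z_n x_i z_n^*)^* \al_g(z_n x_j z_n^*) \bigr) = \tau\bigl(x_i^* \, (\Ad v^n_g \circ \al_g)(x_j)\bigr) \; .$$
Given $z_n$, put $z_{n+1} = u_n z_n$, where $u_n$ is a term of a sequence of unitaries representing $U_n$. Since $Q_{n+1}$ has finite support, Lemma \ref{lem.unitary} allows us to choose this term so that $\|\al_g(u_n) - u_n\|_2 < 2^{-n}\delta$ for $g \in F_n$ and
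$$\bigl| Q_{n+1}(g) \bigl( f^{n+1}_{ij}(g) - q_n(g) f^n_{ij}(g) \bigr) \bigr| \leq \eps_n w(g) \quad\text{for all $g \in \Gamma$ and $i,j \leq n$.}$$
We have $\|v^{n+1}_g - v^n_g\|_2 = \|\al_g(u_n) - u_n\|_2$. So $v^n$ converges to a cocycle $v$ with $\|v_g - 1\|_2 < \delta$ on $F_1$. Put $\beta_g = \Ad v_g \circ \al_g$ and $f_{ij}(g) = \tau(x_i^*\beta_g(x_j))$. Summing the last estimate gives
\begin{equation}\label{eq.action-limit}
|f_{ij} - Q_n f^n_{ij}| \leq 2\eps_n w \quad\text{for all $i,j \leq n$.}
\end{equation}
This proves property 2 and shows that $f_{ij} \in \ell^1(\Gamma)$.

By the Schur test, $\delta_g \otimes e_j \mapsto \beta_g(x_j)$ extends to a bounded intertwiner $\Theta_n : \ell^2(\Gamma) \otimes \C^n \to L^2(M) \ominus \C 1$, and $\Theta_n^*\Theta_n$ has kernel $f_{ij}(h^{-1}g)$. The kernel $((Q_n - c_n\delta_e) f^n_{ij})(h^{-1}g)$ is a pointwise product of positive semidefinite kernels, and $f^n_{ij}(e) = \delta_{i,j}$. So $(Q_n f^n_{ij})(h^{-1}g)$ is the kernel of an operator that dominates $c_n 1$. By \eqref{eq.action-limit} and the Schur test, $\Theta_n^*\Theta_n \geq (c_n - 2n\eps_n)1$.

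Thus $\Theta_n$ is bounded below and its range $H_n$ is closed. With $H_0 = \{0\}$, the $H_n$ increase and have dense union in $L^2(M) \ominus \C 1$. Since $\Theta_n$ extends $\Theta_{n-1}$, it induces an invertible intertwiner from $\ell^2(\Gamma)$ onto $H_n/H_{n-1} \cong H_n \ominus H_{n-1}$. By polar decomposition, each $H_n \ominus H_{n-1}$ is a copy of $\lambda$. This proves property 1.
\end{proof}

\section{Concluding remarks and open problems}\label{sec.remarks}

Separability cannot be dropped from Theorems \ref{thmA} and \ref{thmC}, since by \cite{MV23} even ergodicity may then be out of reach. Also, the dense set in Theorem \ref{thmA} need not contain a dense $G_\delta$.

\begin{remark}\label{rem.meager}
Let $M$ be a type III$_1$ factor with separable predual that has an almost periodic faithful normal state, for example the amenable one. Then the mixing states are meager in $\St(M)$. Indeed, fix $x \in M \setminus \C 1$. By \eqref{eq.continuity}, the sets
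$$O_n = \bigl\{ \vphi \in \St(M) \bigm| |f^\vphi_{x,x}(t)| > f^\vphi_{x,x}(0)/2 \;\text{ for some } t > n \bigr\}$$
are open. They contain all almost periodic states, so they are dense by \cite[Theorem 4]{CS76}. No state in $\bigcap_n O_n$ is mixing.
\end{remark}

\begin{problem}
Is there a type III$_1$ factor with separable predual on which a generic faithful normal state is mixing?
\end{problem}

\begin{remark}\label{rem.bicentralizer}
Without \cite{HM26}, Section \ref{sec.states} proves Theorem \ref{thmB} for all III$_1$ factors with separable predual and trivial bicentralizer. Conversely, a freely mixing state $\vphi$ forces the bicentralizer to be trivial. To see this, put $\iota(x) = (\si^\vphi_n(x))^\om$. The subalgebras $M$ and $\iota(M)$ of $M^\om$ are free, and they are globally invariant under the modular group of $\vphi^\om$ by \cite[Theorem 4.1]{AH12}. So $(M,\vphi)$ is selfless in the sense of \cite{HM25}, and its bicentralizer is trivial by \cite[Theorem A]{HM25}.
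\end{remark}

In \cite[Section 4]{MV23}, ergodic states are also studied relative to an inclusion. The corresponding question for our results is the following.

\begin{problem}
Let $E : M \to N$ be a faithful normal conditional expectation onto a type III$_1$ subfactor, with $M_*$ separable. Which conditions on $E$ characterize the existence of a Lebesgue state $\vphi$ on $M$ with $\vphi \circ E = \vphi$?
\end{problem}

\end{document}
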